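\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vc}{\mathbf{c}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\ho}{\widehat{\omega}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[The spectrum of the uniform exponents]
{The spectrum of the uniform exponents of Diophantine approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A real $n\times m$ matrix has $m+n-1$ uniform exponents of approximation,
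one for each dimension of the approximating rational subspaces. When
$m+n=3$, Jarn\'{\i}k showed in 1938 that either exponent determines the
other. In higher dimension, German proved inequalities between the first
exponent and the last. For a single linear form, these were shown to be
optimal by Marnat and by Schmidt and Summerer, and Marnat proved that the
full family of exponents satisfies no algebraic relation. We determine
the set of values of the full family for all $m$ and $n$, and show that
each value is taken at a matrix with algebraically independent entries.
It follows that German's inequalities are optimal in every dimension.
For a single linear form, we describe the spectrum by explicit
inequalities between three consecutive exponents.
\end{abstract}

\maketitle

\section{Introduction}

Fix positive integers $m$ and $n$ with $d:=m+n\ge 3$, and let $\Theta$ be
a real matrix with $n$ rows and $m$ columns. Its uniform exponent
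$\ho(\Theta)$ is the supremum of the numbers $\omega$ such that
\[
 \|\vx\|\le X,\qquad \|\Theta\vx+\vy\|\le X^{-\omega}
\]
has a non-zero solution $(\vx,\vy)\in\Z^m\times\Z^n$ for every large $X$.
By Dirichlet's theorem, it is at least $m/n$. In 1938, V.~Jarn\'{\i}k
\cite{Ja} found that a matrix $\Theta=(\theta_1\ \theta_2)$ and its
transpose ${}^t\Theta$ satisfy
\[
 \ho({}^t\Theta)=1-\frac{1}{\ho(\Theta)}
\]
when $1,\theta_1,\theta_2$ are linearly independent over $\Q$. For larger
matrices, he and A.~Apfelbeck \cite{Ap} obtained inequalities, which
O.~German improved in 2012 \cite{Ge1}. To state the improvement, put
\[
 G_{m,n}(\alpha)=
 \begin{cases}
  (n-1)/(m-\alpha) &\text{if $\alpha\le 1$,}\\
  (n-\alpha^{-1})/(m-1) &\text{if $\alpha>1$,}
 \end{cases}
\]
with the conventions $1/0=\infty$ and $1/\infty=0$, and call a matrix
\emph{irrational} if at least one of its entries is irrational.

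\begin{theoremA}[German]
Every irrational $n\times m$ matrix $\Theta$ satisfies
$\ho({}^t\Theta)\ge G_{m,n}(\ho(\Theta))$.
\end{theoremA}

When $m$ or $n$ is $1$, this was shown to be best possible by
W.~M.~Schmidt and L.~Summerer \cite{SS2} and by A.~Marnat \cite{Ma}. As
far as we know, the question has remained open for $m,n\ge2$. A survey
of the subject is given in \cite{Ge3}.

The two exponents are the extreme members of a family of $d-1$ exponents.
Building on work of Schmidt \cite{Sc1}, M.~Laurent \cite{La} introduced
the intermediate exponents of a row or a column, and German \cite{Ge2}
extended them to all matrices and proved several inequalities between
them. Each comes in an ordinary and a uniform version. For a row or a
column, the set of values of the ordinary family, called its
\emph{spectrum}, was determined by D.~Roy \cite{Ro2}. The uniform family
was studied by Marnat \cite{Ma}, but its spectrum seems to have been
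known only for $d=3$. Here we determine it for all $m$ and $n$, and we
deduce that Theorem~A is always optimal.

\section{Main result and notation}

We use Euclidean norms on $\R^d=\R^m\times\R^n$ and its exterior powers,
and operator norms for matrices. The constants implied by $O$, $\ll$
and $\gg$ depend only on $d$. Unless otherwise stated, $k$ denotes an
integer with $1\le k\le d-1$, and we write
\[
 k_0=\max\{0,k-m\},\qquad k_1=\min\{k,n\}.
\]
For $q\in\R$, we set
\[
 N(\Theta)=\begin{pmatrix} I_m&0\\ \Theta&I_n\end{pmatrix},\qquad
 g_q=\begin{pmatrix} I_m&0\\ 0&e^qI_n\end{pmatrix},\qquad
 \Lambda(\Theta,q)=g_qN(\Theta)\Z^d .
\]
If $Z$ is the exterior product of $k$ linearly independent points of
$\Z^d$, we may write $N(\Theta)Z=\sum_{j=k_0}^{k_1}Z_j$, where
$g_qZ_j=e^{jq}Z_j$ for all $q$. The exponent $\ho_k(\Theta)$ is the
supremum of the numbers $\omega>-1$ such that, for every large $X$, some
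product $Z$ of this kind satisfies
\[
 \|Z_j\|\le X^{1-(j-k_0)(1+\omega)}\qquad(k_0\le j\le k_1).
\]
This is the $k$-th uniform exponent of the second type of
\cite[\S2]{Ge2}. The definition given there allows any non-zero $Z$ in
$\bigwedge^k\Z^d$, which makes no difference by Mahler's theory of
compound bodies. We have $\ho_1(\Theta)=\ho(\Theta)$ and
$\ho_{d-1}(\Theta)=\ho({}^t\Theta)$ (see \cite{Ge2}). When $n=1$, our
$\ho_k$ is the exponent denoted $\ho_{m-k}$ in \cite{Ma}, where the
following is proved.

\begin{theoremB}[Marnat]
Let $m\ge3$, and let $\Theta=(\theta_1\ \cdots\ \theta_m)$ run through
the rows for which $1,\theta_1,\dots,\theta_m$ are linearly independent
over $\Q$. Then the set of values of $(\ho_1,\dots,\ho_m)$ has non-empty
interior in $\R^m$.
\end{theoremB}

We work in the setting of parametric geometry of numbers \cite{SS1}. For
a lattice $\Lambda$ of $\R^d$, let $S_k(\Lambda)$ be the least value of
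$\log\|\vz_1\wedge\cdots\wedge\vz_k\|$ for linearly independent points
$\vz_1,\dots,\vz_k$ of $\Lambda$, and put
$S_k(\Theta,q)=S_k(\Lambda(\Theta,q))$. With $q=(1+\omega)\log X$, the
inequalities defining $\ho_k$ read $\|g_qZ_j\|\le Xe^{k_0q}$. Hence
\begin{equation}\label{eq:psi}
 \psi_k(\Theta):=\limsup_{q\to\infty}\frac{S_k(\Theta,q)}{q}
 =k_0+\frac{1}{1+\ho_k(\Theta)}\,,
\end{equation}
and it suffices to find the values of $(\psi_1,\dots,\psi_{d-1})$.

A \emph{balanced pair} is a point
$\vc=(\va,\vb)\in[0,\infty)^m\times[0,\infty)^n$ with
\[
 a_1+\cdots+a_m=b_1+\cdots+b_n .
\]
We denote this sum by $|\vc|$. Let $A\colon[0,m]\to\R$ be the function,
affine between consecutive integers, whose value at an integer $i$ is the
sum of the $i$ smallest coordinates of $\va$. Define $B\colon[0,n]\to\R$
from $\vb$ in the same way. If $\vc\ne0$, Lemma~\ref{lem:phi} below shows
that the equation
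\[
 A(k-x)+B(n-x)=|\vc|
\]
has exactly one solution $x$ in $[k_0,k_1]$. We call it $\varphi_k(\vc)$.
The spectrum is generated by these numbers in the following sense.

\begin{theoremC}
For $(\psi_1,\dots,\psi_{d-1})\in\R^{d-1}$, the following conditions are
equivalent.
\begin{itemize}
\item[(i)] There is an irrational $n\times m$ matrix $\Theta$ with
 $\psi_k(\Theta)=\psi_k$ for each $k$.
\item[(ii)] There is such a matrix whose entries are algebraically
 independent over $\Q$.
\item[(iii)] There are finitely many non-zero balanced pairs
 $\vc_1,\dots,\vc_s$ such that
 $\psi_k=\max\{\varphi_k(\vc_1),\dots,\varphi_k(\vc_s)\}$ for each $k$.
\item[(iv)] We have $k_0\le\psi_k\le k_1$ for each $k$ and, for each
 $\ell=1,\dots,d-1$, the system
 \begin{gather*}
  0\le a_1\le\cdots\le a_m,\qquad 0\le b_1\le\cdots\le b_n,\qquad
  \textstyle\sum a_i=\sum b_j=1,\\
  A(k-\psi_k)+B(n-\psi_k)\le 1\qquad(1\le k\le d-1)
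 \end{gather*}
 has a solution for which the last inequality is an equality at $k=\ell$.
\end{itemize}
\end{theoremC}

The system in (iv) is linear in $(\va,\vb)$, and its coefficients are
piecewise affine functions of the $\psi_k$. Thus one decides whether a
point is in the spectrum by linear programming, and the spectrum is
semi-algebraic by the Tarski--Seidenberg theorem. Since (i) and (ii) are
equivalent, it does not depend on which of the usual irrationality
conditions is imposed on $\Theta$. In two cases we eliminate $\va$ and
$\vb$ explicitly.

\begin{corollary}\label{cor:matrix}
Suppose that $m,n\ge2$. As $\Theta$ runs through the $n\times m$ matrices
with algebraically independent entries, the values of
$(\ho(\Theta),\ho({}^t\Theta))$ are exactly the pairs
$(\alpha,\beta)\in[m/n,\infty]\times[n/m,\infty]$ with
\[
 \beta\ge G_{m,n}(\alpha)\quad\text{and}\quad\alpha\ge G_{n,m}(\beta).
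\]
\end{corollary}

\begin{corollary}\label{cor:row}
Suppose that $n=1$ and $m\ge2$. As $\Theta$ runs through the rows
$(\theta_1\ \cdots\ \theta_m)$ for which $1,\theta_1,\dots,\theta_m$ are
linearly independent over $\Q$, the values of
$\big((1+\ho_1)^{-1},\dots,(1+\ho_m)^{-1}\big)$ are exactly the points
$(\psi_1,\dots,\psi_m)\in[0,1)^m$ which, with $\psi_0=0$ and
$\psi_{m+1}=1$, satisfy
\begin{equation}\label{eq:row1}
 \psi_{k-1}-2\psi_k+\psi_{k+1}\ge
 \psi_{k-1}\max\{0,\,2\psi_{k+1}-3\psi_k\}\qquad(1\le k\le m)
\end{equation}
and
\begin{equation}\label{eq:row2}
 \psi_{m-1}\psi_m\max\left\{\frac{1}{1+\psi_{m-2}-\psi_{m-1}},\,
 \frac{1-2\psi_{m-2}}{(1-\psi_{m-2})(1-\psi_{m-1})}\right\}\le2\psi_m-1 .
\end{equation}
\end{corollary}

For $m=2$, these inequalities force $1-\psi_1-2\psi_2+3\psi_1\psi_2=0$,
which is Jarn\'{\i}k's identity. Corollary~\ref{cor:row} is proved in
Section~\ref{sec:row}.

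Let us deduce Corollary~\ref{cor:matrix} from Theorem~C. The conditions
are necessary by Theorem~A. For the converse, note that a non-zero
balanced pair with $\va$ and $\vb$ arranged in non-decreasing order has
\[
 \varphi_1(\vc)=\frac{a_1}{a_1+b_n},\qquad
 \varphi_{d-1}(\vc)=n-1+\frac{b_1}{b_1+a_m}.
\]
By \eqref{eq:psi} and Theorem~C, the coordinatewise minimum of any two
points of the form $(b_n/a_1,\,a_m/b_1)$ is therefore attained. Let
$(\alpha,\beta)$ be as in the corollary. By symmetry, it is enough to find
one pair with $b_n/a_1=\alpha$ and $a_m/b_1\ge\beta$. If
$\alpha\ge m/(n-1)$, we take $\vb=(0,1,\dots,1)$ and $a_1=1/\alpha$, and
we let $a_2=\cdots=a_m$ be determined by the balance condition. If
$\alpha<m/(n-1)=G_{n,m}(\infty)$, then by continuity
$\alpha=G_{n,m}(\beta')$ for some finite $\beta'\ge\beta$. We take
\begin{align*}
 \va&=(1,\dots,1), & \vb&=(1/\beta',\alpha,\dots,\alpha)
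   &&\text{if $\beta'>1$,}\\
 \va&=(1/\alpha,\dots,1/\alpha,\beta'), & \vb&=(1,\dots,1)
   &&\text{if $\beta'\le1$.}
\end{align*}
These pairs are balanced by the definition of $G_{n,m}$, they are
correctly ordered because $\alpha\beta'\ge1$, and they give the point
$(\alpha,\beta')$. This proves the corollary.

To explain the role of balanced pairs in Theorem~C, we attach to each of
them the matrices
\[
 D(\vc,q)=\diag(e^{a_1},\dots,e^{a_m},e^{q-b_1},\dots,e^{q-b_n}),
\]
and we denote by $R_k(\vc,q)$ the sum of the $k$ smallest terms of the
list
\[
 a_1,\dots,a_m,\ q-b_1,\dots,q-b_n .
\]
Then $S_k(D(\vc,q)\Z^d)=R_k(\vc,q)$, and
$R_k(T\vc,Tq)=TR_k(\vc,q)$ for $T>0$. We first show that, among all
lattices with given successive minima, these rectangular lattices are the
ones that degenerate fastest. More precisely, for each $p$ there is a
pair $\vc$ such that, up to bounded terms, all the functions
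$R_k(\vc,\cdot)$ lie below the functions $S_k(\Theta,\cdot)$ and meet them
at $p$. This yields every constraint on the uniform exponents. The
argument starts from the permutation of coordinates that is used to prove
Davenport's lemma \cite[Chap.~IV, \S3]{Sc2}.

In the other direction, we reach any balanced pair from $0$ in at most
$d$ steps, none of which produces too large a value of $S_k/q$, and we
realize each step by a small change in a rational matrix. The steps are
of the same nature as the switches in the $n$-systems of Roy \cite{Ro1}
and in the templates of Das, Fishman, Simmons and Urba\'nski \cite{DFSU},
but we do not need the existence theorems of those papers. We then add up
such matrices at widely separated scales, in the spirit of Khintchine's
construction of singular systems \cite{Kh}. The resulting matrices are of
Liouville type, so we do not address the joint spectrum of the ordinary
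and uniform exponents, for which see \cite{RR}.

We end this section by relating $R_k$ to $\varphi_k$. For a balanced pair
$\vc$, put
\[
 F_k(\vc,x)=A(k-x)+B(n-x)-|\vc|\qquad(k_0\le x\le k_1).
\]
This function of $x$ is convex, non-increasing, and affine between
consecutive integers. The least sum of $k-j$ of the numbers $a_i$ and $j$
of the numbers $q-b_i$ is $jq+F_k(\vc,j)$. Therefore
\begin{equation}\label{eq:R}
 R_k(\vc,q)=\min_{k_0\le x\le k_1}\big(xq+F_k(\vc,x)\big).
\end{equation}

\begin{lemma}\label{lem:phi}
If $\vc\ne0$, then $F_k(\vc,\cdot)$ has a unique zero $\varphi_k(\vc)$,
and $\varphi_k(\vc)<k_1$. We have $F_k(\vc,x)\le0$ if and only if
$x\ge\varphi_k(\vc)$, and
\[
 \varphi_k(\vc)=\max_{q>0}\frac{R_k(\vc,q)}{q}.
\]
The function $\varphi_k$ is continuous on the set of non-zero balanced
pairs, and $\varphi_k(T\vc)=\varphi_k(\vc)$ for $T>0$.
\end{lemma}

\begin{proof}
We have $F_k(\vc,k_0)\ge0$ because $k-k_0=m$ or $n-k_0=n$. We have
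$F_k(\vc,k_1)<0$ because $B(n-k)\le(n-k)|\vc|/n$ if $k\le n$, and
$A(k-n)\le(k-n)|\vc|/m$ if $k\ge n$. By convexity there is a unique zero
$x_0$, the function is positive to the left of $x_0$ and negative to the
right, and its right derivative at $x_0$ is $-q_0$ for some $q_0>0$. By
\eqref{eq:R} we get $R_k(\vc,q)\le x_0q$ for all $q$, with equality at
$q=q_0$. Finally, $F_k$ is continuous in $(\vc,x)$ and homogeneous in
$\vc$, so the last assertions follow from the uniqueness of the zero.
\end{proof}

\section{Comparison with rectangular lattices}

We denote by $\ve_1,\ve_2,\dots$ the vectors of the canonical basis.

\begin{lemma}\label{lem:compare}
Let $\Lambda$ be a lattice of $\R^d$, let $\vz_1,\dots,\vz_d\in\Lambda$ be
linearly independent points whose norms are its successive minima
$\lambda_1\le\cdots\le\lambda_d$, and put
$V_j=\langle\vz_1,\dots,\vz_j\rangle_\R$ for $0\le j\le d$. There is a
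permutation $\pi$ of $\{1,\dots,d\}$ such that:
\begin{itemize}
\item[1)] for each $j$, the coordinates of index $\pi(1),\dots,\pi(j)$
 define an isomorphism from $V_j$ to $\R^j$;
\item[2)] for each matrix $D=\diag(e^{\tau_1},\dots,e^{\tau_d})$ and each
 $k$,
 \[
  S_k(D\Lambda)\ge\min_{H}\sum_{j\in H}
  \big(\log\lambda_j+\tau_{\pi(j)}\big)-O(1),
 \]
 where $H$ runs through the subsets of $\{1,\dots,d\}$ with $k$ elements.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $\pi(1),\dots,\pi(j-1)$ have been chosen. As $\dim V_j=j$,
there is a non-zero $\vw_j\in V_j$ whose coordinates with these indices
vanish. Let $\pi(j)$ be the index of a coordinate of $\vw_j$ of largest
absolute value, and scale $\vw_j$ so that this coordinate is $1$. This
defines $\pi$. After renumbering the coordinates, we may assume that
$\pi$ is the identity. Then the matrix with columns $\vw_1,\dots,\vw_d$
is lower triangular, with diagonal entries $1$ and all entries in
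$[-1,1]$. Its first $j$ columns form a basis of $V_j$, and 1) follows.

Let $M$ be a sublattice of $\Lambda$ of rank $k$, let $U$ be its span, and
let $Z$ be the exterior product of a basis of $M$. Let
$J=\{j_1<\cdots<j_k\}$ be the set of indices $j$ for which
$U\cap V_j\ne U\cap V_{j-1}$. Since $U\cap V_{j_i-1}$ has dimension $i-1$,
and since the points of $\Lambda$ outside $V_{j_i-1}$ have norm at least
$\lambda_{j_i}$, the $i$-th minimum of $M$ is at least $\lambda_{j_i}$.
Minkowski's second theorem gives
\begin{equation}\label{eq:covol}
 \|Z\|\gg\prod_{j\in J}\lambda_j .
\end{equation}

For two sets of $k$ indices, write $I\le H$ if, for each $i$, the $i$-th
smallest element of $I$ is at most that of $H$. Denote by $\vw_I$ and
$\ve_I$ the corresponding exterior products. As $U$ has a basis whose
$i$-th member lies in $V_{j_i}$, we can write
\[
 Z=\sum_{I\le J}t_I\vw_I=\sum_H z_H\ve_H .
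\]
Each $\vw_I$ is the sum of $\ve_I$ and of a linear combination, with
bounded coefficients, of the $\ve_H$ with $H\ge I$ and $H\ne I$. So
$(z_H)_{H\le J}$ is the image of $(t_I)_{I\le J}$ under a unipotent
triangular matrix with bounded entries. The inverse of this matrix is
bounded as well, whence
\[
 \|Z\|\ll\max_{I\le J}|t_I|\ll\max_{H\le J}|z_H| .
\]
Choose $H\le J$ realizing the last maximum. By \eqref{eq:covol}, we have
$|z_H|\gg\prod_{j\in H}\lambda_j$, and so
$\|DZ\|\gg\prod_{j\in H}\lambda_je^{\tau_j}$. This proves 2).
\end{proof}

\begin{lemma}\label{lem:tangent}
Let $\Theta$ be an irrational matrix. For each $p\ge0$ there is a balanced
pair $\vc(p)$ such that:
\begin{itemize}
\item[1)] $S_k(\Theta,q)\ge R_k(\vc(p),q)-O(1)$ for each $k$ and each
 $q\ge0$;
\item[2)] $S_k(\Theta,p)\le R_k(\vc(p),p)+O(1)$ for each $k$;
\item[3)] $|\vc(p)|$ tends to infinity with $p$.
\end{itemize}
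\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:compare} to $\Lambda=\Lambda(\Theta,p)$, and put
$\mu_{\pi(j)}=\log\lambda_j$. Let $i=\pi(j)$. If $i\le m$, the $i$-th
coordinate takes integer values on $\Lambda$ and is non-zero at one of the
points $\vz_1,\dots,\vz_j$, so $\mu_i\ge0$. If $i>m$, the point $e^p\ve_i$
belongs to $\Lambda$. Its coordinates of index $\pi(1),\dots,\pi(j-1)$
vanish, so it is not in $V_{j-1}$, and thus $\mu_i\le p$. It follows that
the vectors
\[
 (\mu_1,\dots,\mu_m)\quad\text{and}\quad(p-\mu_{m+1},\dots,p-\mu_d)
\]
have non-negative coordinates. Since $\Lambda$ has covolume $e^{np}$,
Minkowski's second theorem shows that their sums of coordinates differ by
$O(1)$. Reducing the coordinates of one of them by $O(1)$, we get a
balanced pair $\vc(p)$. Then 1) is Lemma~\ref{lem:compare} with
$D=g_{q-p}$, while 2) follows from
$\|\vz_1\wedge\cdots\wedge\vz_k\|\le\lambda_1\cdots\lambda_k$.

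If 3) fails, then $\mu_1,\dots,\mu_m$ are bounded along an unbounded set
of values of $p$. For these $p$ we have $\lambda_m\le C$ with $C$ fixed,
so there are $m$ linearly independent integer points $(\vx,\vy)$ with
$\|\vx\|\le C$ and $\|\Theta\vx+\vy\|\le Ce^{-p}$. They lie in a finite
set, and so the same $m$ points occur for arbitrarily large $p$. These
satisfy $\Theta\vx+\vy=0$, which forces $\Theta$ to be rational.
\end{proof}

\section{The recursive step}

The step has a combinatorial half and an arithmetic half. The first
attaches a predecessor to each non-zero balanced pair.

\begin{lemma}\label{lem:pred}
Let $\vc=(\va,\vb)$ be a non-zero balanced pair, and let $p$ be its
largest coordinate. There are indices $i,j$ and a number $t>0$ with
$a_i+b_j=p+t$ such that $\vc'=(\va-t\ve_i,\,\vb-t\ve_j)$ is a balanced
pair with fewer non-zero coordinates than $\vc$ and such that, for
each $k$:
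\begin{itemize}
\item[1)] $R_k(\vc',q)\ge R_k(\vc,q)$ when $q\le p$;
\item[2)] $R_k(\vc',q)\le\varphi_k(\vc)q$ when $q\ge0$.
\end{itemize}
In particular, $\varphi_k(\vc')\le\varphi_k(\vc)$ if $\vc'\ne0$.
\end{lemma}

\begin{proof}
If $p$ is a coordinate $b_j$ of $\vb$, let $t=a_i$ be the smallest
positive coordinate of $\va$. Otherwise $p=a_i$ for some $i$, and we let
$t=b_j$ be the smallest positive coordinate of $\vb$. In both cases,
$a_i+b_j=p+t$ and $\vc'$ is a balanced pair with fewer non-zero
coordinates.

In passing from $\vc$ to $\vc'$, the terms $a_i$ and $q-b_j$ of the list
defining $R_k$ are replaced by $a_i-t$ and $q-b_j+t$. Their sum is
unchanged. If $q\le p$, both new terms are at least $q-b_j$, because
$a_i-t=p-b_j$. So each sum of $k$ terms of the new list is at least some
sum of $k$ terms of the old one. This proves 1).

Let $A'$ and $B'$ be the functions attached to $\vc'$. We claim that
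\[
 A(y)+B(z)\le|\vc|\quad\Longrightarrow\quad A'(y)+B'(z)\le|\vc'|=|\vc|-t .
\]
The claim is symmetric in $\va$ and $\vb$, so we may assume that $t$ is
the smallest positive coordinate of $\va$. Let $r$ be the number of zero
coordinates of $\va-t\ve_i$. If $y\le r$, then $A'(y)=0$ and
$B'(z)\le|\vc'|$. If $y\ge r$, then $A'(y)=A(y)-t$ and $B'(z)\le B(z)$.
This proves the claim. It gives $F_k(\vc',\varphi_k(\vc))\le0$, and 2)
follows from \eqref{eq:R}. The last assertion then follows from
Lemma~\ref{lem:phi}.
\end{proof}

For the second half, we need some estimates on how $S_k$ varies. If
$\|P\|\le K$ and $\|P^{-1}\|\le K$, then
$|S_k(P\Lambda)-S_k(\Lambda)|\le d\log K$ for any lattice $\Lambda$. Since
\begin{equation}\label{eq:shift}
 \Lambda(\Theta,q)=N\big(e^q(\Theta-\Theta')\big)\,\Lambda(\Theta',q),
\end{equation}
we deduce that
\begin{equation}\label{eq:close}
 S_k(\Theta,q)=S_k(\Theta',q)+O(1)
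 \quad\text{if }\ \|\Theta-\Theta'\|\le de^{-q}.
\end{equation}
Moreover, if $r$ is a positive integer for which $r(\Theta-\Theta')$ has
integer entries, then each of the two lattices contains $r$ times the
other, and so
\begin{equation}\label{eq:rational}
 |S_k(\Theta,q)-S_k(\Theta',q)|\le d\log r .
\end{equation}

For $K\ge1$, let $\cP(K)$ be the set of invertible $d\times d$ matrices
$P$ which map $\R^m\times\{0\}$ to itself and satisfy $\|P\|\le K$ and
$\|P^{-1}\|\le K$. We say that $\Theta$ is \emph{$K$-split of type $\vc$
at $p$} if
\[
 \Lambda(\Theta,p)=P\,D(\vc,p)\,\Z^d\quad\text{for some $P\in\cP(K)$.}
\]
In that case $\Theta$ is rational, because the lattice has $m$ linearly
independent points in $\R^m\times\{0\}$. Also, $\Theta$ is then $K$-split
of type $\vc$ at each $q\ge p$. Indeed, $g_{q-p}Pg_{p-q}$ is obtained by
multiplying the upper right block of $P$ by $e^{p-q}$. It is thus a convex
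combination of $P$ and of its conjugate by $\diag(I_m,-I_n)$, so its norm
is at most $K$, and the same applies to its inverse. Consequently
\begin{equation}\label{eq:split}
 |S_k(\Theta,q)-R_k(\vc,q)|\le d\log K\qquad(q\ge p).
\end{equation}

\begin{lemma}\label{lem:step}
Let $\vc$, $\vc'$ and $p$ be as in Lemma~\ref{lem:pred}, and suppose that
$\Theta'$ is $K$-split of type $\vc'$ at $p$. Then there is a matrix
$\Theta$ with $\|\Theta-\Theta'\|\le e^{-p}$ which is $21K^3$-split of
type $\vc$ at $p$.
\end{lemma}

\begin{proof}
Let $i,j,t$ be as in Lemma~\ref{lem:pred}, and put $\rho=e^{a_i-t}$. The
diagonal entries of index $i$ and $m+j$ are $\rho$ and $\rho e^t$ in
$D(\vc',p)$, while they are $\rho e^t$ and $\rho$ in $D(\vc,p)$. The other
entries of the two matrices agree. For a positive integer $r$ and
$\xi=e^t/r$, we have
\[
 \begin{pmatrix}1&0\\ \xi&1\end{pmatrix}
 \begin{pmatrix}1&0\\ 0&e^t\end{pmatrix}
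 \begin{pmatrix}r&1\\ -1&0\end{pmatrix}
 =\begin{pmatrix}\xi^{-1}&1\\ 0&\xi\end{pmatrix}
 \begin{pmatrix}e^t&0\\ 0&1\end{pmatrix},
\]
where the third factor on the left lies in $\mathrm{SL}_2(\Z)$. Let $E$ be
the $d\times d$ matrix whose only non-zero entry is a $1$ in position
$(m+j,i)$. Let $Q$ be the matrix which acts on the plane
$\langle\ve_i,\ve_{m+j}\rangle_\R$ as the first factor on the right, and
which fixes the other basis vectors. Then
\begin{equation}\label{eq:exchange}
 (I_d+\xi E)\,D(\vc',p)\,\Z^d=Q\,D(\vc,p)\,\Z^d .
\end{equation}
We choose $r$ with $3K^2e^t\le r\le6K^2e^t$. Then $\xi\le1/(3K^2)$ and
$Q\in\cP(7K^2)$.

Write $\Lambda(\Theta',p)=PD(\vc',p)\Z^d$ with $P\in\cP(K)$, and decompose
\[
 W=P(I_d+\xi E)P^{-1}
  =\begin{pmatrix}W_{11}&W_{12}\\ W_{21}&W_{22}\end{pmatrix}
\]
into blocks according to $\R^m\times\R^n$. Since $\|W-I_d\|\le1/3$, the
block $W_{22}$ is invertible, and $Y=W_{22}^{-1}W_{21}$ has norm at most
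$1/2$. The lower left block of $P_1=WN(-Y)$ is zero. As $W^{\pm1}$ and
$N(\pm Y)$ have norm at most $3/2$, we get $P_1\in\cP(3)$.

Put $\Theta=\Theta'+e^{-p}Y$. Using \eqref{eq:shift}, the relation
$N(Y)=P_1^{-1}W$, and \eqref{eq:exchange}, we obtain
\[
 \Lambda(\Theta,p)=P_1^{-1}P\,(I_d+\xi E)\,D(\vc',p)\,\Z^d
 =P_1^{-1}PQ\,D(\vc,p)\,\Z^d ,
\]
with $P_1^{-1}PQ\in\cP(21K^3)$.
\end{proof}

\section{The main construction}

Iterating the two preceding lemmas gives the rational matrices from which
our examples are built.

\begin{lemma}\label{lem:block}
Let $\vc$ be a non-zero balanced pair and let $X\ge1$. There are a
rational matrix $\Delta$ with $\|\Delta\|\le e^{-X}$ and numbers
$q_1,\dots,q_{d-1}\ge X$ such that, for each $k$:
\begin{itemize}
\item[1)] $S_k(\Delta,q)\le\varphi_k(\vc)q+O(1)$ for each $q\ge0$;
\item[2)] $S_k(\Delta,q_k)\ge\varphi_k(\vc)q_k-O(1)$.
\end{itemize}
Moreover, {\rm 1)} holds for any matrix $\Delta$ with a single non-zero
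entry, equal to $1/r$ for an integer $r\ge2$.
\end{lemma}

\begin{proof}
Repeated use of Lemma~\ref{lem:pred} gives balanced pairs
\[
 \vc^{(0)}=0,\quad\vc^{(1)},\quad\dots,\quad\vc^{(u)}=\vc
 \qquad(1\le u\le d),
\]
each of which is the predecessor of the next. Let $p_v$ be the largest
coordinate of $\vc^{(v)}$, so that $0=p_0<p_1\le\cdots\le p_u$, and put
$p_{u+1}=\infty$. By Lemma~\ref{lem:phi}, there is $q_k>0$ with
$R_k(\vc,q_k)=\varphi_k(\vc)q_k$. These data may all be multiplied by the
same positive number without changing $\varphi_k(\vc)$. So we may assume
that $p_1\ge X+\log d$ and that each $q_k$ is at least $X$.

The matrix $\Delta^{(0)}=0$ is $1$-split of type $0$ at $0$. Since a split
matrix remains split at larger values of the parameter,
Lemma~\ref{lem:step} provides, for $v=1,\dots,u$, a matrix $\Delta^{(v)}$
which is $K_v$-split of type $\vc^{(v)}$ at $p_v$, with
\[
 \|\Delta^{(v)}-\Delta^{(v-1)}\|\le e^{-p_v}.
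\]
Here $K_0=1$ and $K_v=21K_{v-1}^3$, so $K_v=O(1)$. The matrix
$\Delta=\Delta^{(u)}$ is rational, and
$\|\Delta\|\le de^{-p_1}\le e^{-X}$.

Let $q\ge0$, and choose $v$ with $p_v\le q<p_{v+1}$. Then
$\|\Delta-\Delta^{(v)}\|\le de^{-q}$, so \eqref{eq:close} and
\eqref{eq:split} give
\[
 S_k(\Delta,q)=R_k(\vc^{(v)},q)+O(1).
\]
Applying Lemma~\ref{lem:pred} to $\vc^{(u)},\dots,\vc^{(v+1)}$ in turn, or
Lemma~\ref{lem:phi} if $v=u$, we find that
\[
 R_k(\vc,q)\le R_k(\vc^{(v)},q)\le\varphi_k(\vc)q .
\]
This proves 1) and 2).

Finally, let $\Delta$ have the single non-zero entry $1/r$, in position
$(j,i)$. Put $t=\log r$ and $\vc^*=(t\ve_i,t\ve_j)$. For $0\le q\le t$,
the estimate \eqref{eq:close} with $\Theta'=0$ gives
$S_k(\Delta,q)=k_0q+O(1)$, which implies 1). By \eqref{eq:shift} and by
\eqref{eq:exchange} with $\xi=1$, we have
\[
 \Lambda(\Delta,t)=(I_d+E)\,D(0,t)\,\Z^d=Q\,D(\vc^*,t)\,\Z^d
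 \quad\text{with } Q\in\cP(2).
\]
So $S_k(\Delta,q)\le\varphi_k(\vc^*)q+O(1)$ for $q\ge t$. The pair
$\vc^{(1)}$ has predecessor $0$, so it coincides with $\vc^*$ up to a
factor and up to the order of the coordinates of $\va$ and of $\vb$. Hence
$\varphi_k(\vc^*)=\varphi_k(\vc^{(1)})\le\varphi_k(\vc)$, and 1) holds for
$q\ge t$ as well.
\end{proof}

\begin{lemma}\label{lem:sum}
Let $\vc_1,\dots,\vc_s$ be non-zero balanced pairs. There is a matrix
$\Theta$ with algebraically independent entries such that
$\psi_k(\Theta)=\max_\ell\varphi_k(\vc_\ell)$ for each $k$.
\end{lemma}

\begin{proof}
Let $f_1,f_2,\dots$ be the non-zero polynomials with integer coefficients
in the $mn$ entries of a matrix. Starting from $\Theta_0=0$ and $X_0=1$,
we construct rational matrices $\Theta_{\nu+1}=\Theta_\nu+\Delta_\nu$ and
numbers $X_{\nu+1}$ with
\begin{equation}\label{eq:scales}
 \|\Delta_\nu\|\le e^{-X_\nu},\qquad
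 X_{\nu+1}\ge X_\nu+1,\qquad
 X_{\nu+1}\ge(\nu+1)\log r_{\nu+1},
\end{equation}
where $r_\nu$ is the least common denominator of the entries of
$\Theta_\nu$. At each step we choose $\Delta_\nu$ first and $X_{\nu+1}$
afterwards. The steps are grouped in rounds of length $s+mn$, and the
$w$-th round goes as follows.

At its $\ell$-th step, for $\ell=1,\dots,s$, we take for $\Delta_\nu$ the
matrix given by Lemma~\ref{lem:block} for $\vc=\vc_\ell$ and $X=X_\nu$. We
require that $X_{\nu+1}$ exceed the corresponding numbers
$q_1,\dots,q_{d-1}$.

In the remaining $mn$ steps, we treat the entries one at a time, adding to
each a number $1/r$, where $r\ge e^{X_\nu}$ is an integer. We choose $r$
so that $f_w$ remains a non-zero polynomial when the entries treated so
far are replaced by their new values. This excludes only finitely many
$r$ at each step. At the last step of the round we thus have
$f_w(\Theta_{\nu+1})\ne0$, and we take $X_{\nu+1}$ so large that $f_w$ has
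no zero within distance $2e^{-X_{\nu+1}}$ of $\Theta_{\nu+1}$.

By \eqref{eq:scales}, the matrices $\Theta_\nu$ converge to a matrix
$\Theta$ with $\|\Theta-\Theta_\nu\|\le2e^{-X_\nu}$. Hence no $f_w$
vanishes at $\Theta$. For $\nu\ge1$ and $X_\nu\le q\le X_{\nu+1}$, the
estimates \eqref{eq:close}, \eqref{eq:rational} and \eqref{eq:scales} give
\[
 S_k(\Theta,q)=S_k(\Theta_\nu+\Delta_\nu,q)+O(1)
 =S_k(\Delta_\nu,q)+O(1+q/\nu).
\]
Part 1) of Lemma~\ref{lem:block} applies to both kinds of steps, and
yields $\psi_k(\Theta)\le\max_\ell\varphi_k(\vc_\ell)$. Part 2), applied
to the $\ell$-th step of each round, yields
$\psi_k(\Theta)\ge\varphi_k(\vc_\ell)$.
\end{proof}

\section{Proof of Theorem C}

Clearly (ii) implies (i), and Lemma~\ref{lem:sum} shows that (iii) implies
(ii). By Lemma~\ref{lem:phi}, condition (iv) means that, for each
$\ell=1,\dots,d-1$, there is a non-zero balanced pair $\vc$ with
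\begin{equation}\label{eq:witness}
 \varphi_k(\vc)\le\psi_k\ \text{ for each $k$},
 \qquad\text{and}\qquad\varphi_\ell(\vc)=\psi_\ell .
\end{equation}
This is equivalent to (iii). It remains to derive it from (i).

Let $\Theta$ be as in (i), and fix $\ell$. Choose numbers $p_\nu$ tending
to infinity such that $S_\ell(\Theta,p_\nu)/p_\nu$ tends to $\psi_\ell$.
In the notation of Lemma~\ref{lem:tangent}, the numbers
$T_\nu=|\vc(p_\nu)|$ tend to infinity. Passing to a subsequence, we may
assume that $T_\nu^{-1}\vc(p_\nu)$ converges to a balanced pair $\vc$ with
$|\vc|=1$. For each $k$ and each $q>0$, part 1) of that lemma gives
\[
 \psi_k\ge\limsup_{\nu\to\infty}\frac{S_k(\Theta,qT_\nu)}{qT_\nu}
 \ge\lim_{\nu\to\infty}\frac{R_k(T_\nu^{-1}\vc(p_\nu),q)}{q}
 =\frac{R_k(\vc,q)}{q}.
\]
By Lemma~\ref{lem:phi}, it follows that $\psi_k\ge\varphi_k(\vc)$. On the
other hand, part 2) of Lemma~\ref{lem:tangent} and Lemma~\ref{lem:phi}
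give
\[
 \psi_\ell\le\limsup_{\nu\to\infty}\frac{R_\ell(\vc(p_\nu),p_\nu)}{p_\nu}
 \le\lim_{\nu\to\infty}\varphi_\ell\big(T_\nu^{-1}\vc(p_\nu)\big)
 =\varphi_\ell(\vc).
\]
Thus $\vc$ satisfies \eqref{eq:witness}, and the theorem is proved.

\section{Proof of Corollary \ref{cor:row}}\label{sec:row}

Let $n=1$. Then $k_0=0$ and $k_1=1$ for $1\le k\le m$. By Theorem~C, the
set of values in question is described by condition (iv), and by
Lemma~\ref{lem:phi} it lies in $[0,1)^m$. We fix a point
$(\psi_1,\dots,\psi_m)$ of $[0,1)^m$ and put $\psi_0=0$ and
$\psi_{m+1}=1$. In the system of (iv) we have $B(z)=z$. Writing
$A_j=A(j)$, we can identify its solutions with the convex sequences
$0=A_0\le A_1\le\cdots\le A_m=1$ for which
\begin{equation}\label{eq:E}
 (1-\psi_j)A_j+\psi_jA_{j-1}\le\psi_j\qquad(1\le j\le m).
\end{equation}
We first show that (iv) holds if and only if there are real numbers
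$h_1,\dots,h_m$ with
\begin{gather}
 \psi_k-\psi_{k-1}\le h_k\le\min\{\psi_k,\ \psi_{k+1}-\psi_k\}
   \qquad(1\le k\le m),\label{eq:h1}\\
 \frac{\psi_k-h_k}{1-h_k}\le\frac{\psi_{k-1}}{1-\psi_{k-1}}
   \qquad(1\le k\le m),\label{eq:h2}\\
 \frac{\psi_{m-1}\psi_m}{1-h_{m-1}}\le2\psi_m-1.\label{eq:h3}
\end{gather}
Note that $(\psi_k-h)/(1-h)$ is a decreasing function of $h$ for $h<1$.

Suppose that (iv) holds. Given $k$, take a solution $\vc$ with equality in
\eqref{eq:E} for $j=k$, and put $h_k=a_k/(1+a_k)$. The equality means that
\[
 A_k=\frac{\psi_k}{1-h_k},\qquad A_{k-1}=\frac{\psi_k-h_k}{1-h_k}.
\]
In particular $h_k\le\psi_k$. For $q=1+a_k$, the list defining
$R_j(\vc,q)$ is $a_1,\dots,a_m,a_k$, and so
\[
 R_{k\pm1}(\vc,q)=A_k\pm a_k=(\psi_k\pm h_k)q ,
\]
where $R_0(\vc,q)=0$ and $R_{m+1}(\vc,q)=q$. Since $R_j(\vc,q)\le\psi_jq$
for $0\le j\le m+1$, we get \eqref{eq:h1}. The inequality \eqref{eq:h2}
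follows from $A_0=0$ if $k=1$, and from \eqref{eq:E} with $j=k-1$ if
$k\ge2$. Lastly, for $j=m$, the inequality \eqref{eq:E} reads
$\psi_mA_{m-1}\le2\psi_m-1$. For the solution attached to $k=m-1$, this is
\eqref{eq:h3}.

Conversely, suppose that such numbers $h_k$ exist. By \eqref{eq:h3} we
have $\psi_m\ge1/2$, so we may increase $h_m$ to $1-\psi_m$. From
\eqref{eq:h1} we deduce that $0\le h_1\le\cdots\le h_m<1$ and that
\begin{equation}\label{eq:support}
 \psi_k+(j-k)h_k\le\psi_j\qquad(1\le k\le m,\ 0\le j\le m+1).
\end{equation}
Fix $k$, and consider the non-decreasing affine function
\[
 L(j)=\frac{\psi_k+(j-k)h_k}{1-h_k}.
\]
We have $L(k-1)\ge0$. By \eqref{eq:support} with $j=0$ and $j=m+1$, we
also have $L(0)\le0$ and $L(m)\le1$. Moreover $L(m)=1$ if $k=m$. So the
numbers
\[
 A_j=\max\{0,L(j)\}\quad(0\le j<m),\qquad A_m=1
\]
form a non-decreasing convex sequence with $A_0=0$, and they give equality
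in \eqref{eq:E} for $j=k$. Let $1\le j<m$. If $L(j-1)\ge0$, the left side
of \eqref{eq:E} equals
\[
 \frac{\psi_k+(j-k)h_k-\psi_jh_k}{1-h_k},
\]
which is at most $\psi_j$ by \eqref{eq:support}. If $L(j-1)<0$, then $j<k$
and $A_{j-1}=0$. In this case \eqref{eq:E} holds because, by
\eqref{eq:support} and \eqref{eq:h2},
\[
 L(j)\le\frac{\psi_{j+1}-h_k}{1-h_k}
 \le\frac{\psi_{j+1}-h_{j+1}}{1-h_{j+1}}\le\frac{\psi_j}{1-\psi_j}.
\]
Finally, if $k<m$, then $A_{m-1}=L(m-1)\le\psi_{m-1}/(1-h_{m-1})$, and
\eqref{eq:h3} gives \eqref{eq:E} for $j=m$. Thus (iv) holds.

It remains to eliminate the $h_k$. For $h_k<1$, the left inequality in
\eqref{eq:h1} and the inequality \eqref{eq:h2} together say that
$1/(1-h_k)\ge\sigma_k$, where
\[
 \sigma_k=\max\left\{\frac{1}{1+\psi_{k-1}-\psi_k},\
 \frac{1-2\psi_{k-1}}{(1-\psi_{k-1})(1-\psi_k)}\right\}.
\]
They hold for $h_k=\psi_k$, so their least solution $1-1/\sigma_k$ is at
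most $\psi_k$. The other conditions are upper bounds for $h_k$. Therefore
the system \eqref{eq:h1}--\eqref{eq:h3} is solvable if and only if
\[
 \sigma_k(1+\psi_k-\psi_{k+1})\le1\quad(1\le k\le m)
 \qquad\text{and}\qquad
 \sigma_{m-1}\psi_{m-1}\psi_m\le2\psi_m-1 .
\]
Once the denominators are cleared, the first condition becomes
\eqref{eq:row1}. The second is \eqref{eq:row2}.

\end{document}
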